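\documentclass[11pt]{article}

\usepackage{fullpage,times,url,natbib}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bzeta}{\boldsymbol{\zeta}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\tO}{\tilde{\mathcal{O}}}
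\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[1]{\langle#1\rangle}
\newcommand{\secref}[1]{Sec.~\ref{#1}}
\renewcommand{\eqref}[1]{Eq.~(\ref{#1})}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\thmref}[1]{Thm.~\ref{#1}}
\newcommand{\propref}[1]{Proposition~\ref{#1}}
\newcommand{\appref}[1]{Appendix~\ref{#1}}

\title{A Polynomial Quantum Speedup in Nonsmooth Convex Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Minimizing a Lipschitz convex function over the unit ball of $\reals^d$ to accuracy $\epsilon$ takes $\tilde{\Theta}(\min\{d,\epsilon^{-2}\})$ classical first-order queries. Quantum algorithms are known to do no better once $d$ exceeds roughly $\epsilon^{-4}$, and it has been open whether the classical rate is optimal for them in every dimension. We show that it is not, and provide two main results. First, every Lipschitz convex function can be minimized with $\tO(d^{1/3}\epsilon^{-7/6})$ quantum queries to its values, whenever $d\geq1/\epsilon$. This is a polynomial speedup for $\epsilon^{-7/4}\ll d\ll\epsilon^{-5/2}$. At $d=\epsilon^{-2}$ it gives $\tO(d^{11/12})$ queries, against a classical lower bound of $\Omega(d)$. Second, for maxima of polynomially many linear functions whose minimum is of order $-\epsilon$, we need only $\tO(d^{1/4}/\epsilon)$ queries, a speedup for $\epsilon^{-2}\leq d\ll\epsilon^{-4}$. We use the fact that a Lipschitz function is nearly constant on most of a high-dimensional ball, which Kornowski and Shamir used to limit classical smoothing. The same fact lets a quantum algorithm apply the exact gradient of a randomized smoothing as a force, at logarithmic cost and without ever estimating it.
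\end{abstract}

\section{Introduction}

We consider the problem of minimizing a convex, $1$-Lipschitz function $f(\cdot)$ over the unit ball of $\reals^d$ up to an error $\epsilon$, given only oracle access to $f(\cdot)$. Its classical complexity is well understood. The subgradient method uses $\Ocal(\epsilon^{-2})$ first-order queries, cutting plane methods use $\Ocal(d\log(1/\epsilon))$, and every randomized algorithm needs $\Omega(\min\{d,\epsilon^{-2}\})$ \citep{nemirovskiyudin1983,garg2021no}.

A quantum algorithm can query the oracle in superposition, and it is natural to ask whether this reduces the number of queries. One benefit is well established: following \citet{jordan2005fast}, a subgradient can be extracted from polylogarithmically many function values. Thus both classical rates can be attained with a value oracle alone \citep{apeldoorn2020convex,chakrabarti2020quantum,augustino2025fast}. There are also speedups when the gradients are stochastic \citep{sidford2023quantum}, and algorithms that simulate a quantum particle in the potential $f(\cdot)$ \citep{leng2023quantum}, for which \citet{chakrabarti2025speedups} prove a bound of $\tO(d^{3/2}\epsilon^{-2})$. None of these bounds is polynomially smaller than $\min\{d,\epsilon^{-2}\}$, for any $d$ and $\epsilon$.

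In the other direction, \citet{garg2021no} proved that quantum algorithms need $\Omega(\epsilon^{-2})$ queries, using a construction of \citet{bubeck2019complexity} in dimension $d=\tO(\epsilon^{-4})$. The classical lower bound already holds in dimension $\Ocal(\epsilon^{-2})$. Garg et al.\ observed that the particular functions behind it, $\max_i z_ix_i$ with unknown signs $z_i$, can be minimized faster by the group testing algorithm of \citet{belovs2015quantum}, which relies on knowing the coordinate axes. They asked whether the quantum lower bound extends to smaller dimensions, for instance by means of the functions $\max_i\inner{\ba_i,\bx}$ with hidden vectors $\ba_i$. This leaves the following basic question: is there \emph{any} regime of $d$ and $\epsilon$ in which quantum algorithms beat the classical first-order rate on all Lipschitz convex functions?

In our first contribution, we answer this question affirmatively. We give a quantum algorithm that uses $\tO(d^{1/3}\epsilon^{-7/6})$ value queries. For $\epsilon^{-7/4}\ll d\ll\epsilon^{-5/2}$ it makes polynomially fewer queries than any classical algorithm, even one that also receives subgradients. To our knowledge, it is the first such algorithm for the whole class.

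In our second contribution, we consider the functions $\max_i\inner{\ba_i,\bx}$ proposed by Garg et al. For these the same algorithm needs only $\tO(d^{1/4}/\epsilon)$ queries. Hence they cannot give an $\Omega(\epsilon^{-2})$ quantum lower bound in any dimension polynomially smaller than $\epsilon^{-4}$.

Our approach is related to the work of \citet{kornowski2021oracle} on smoothing. They proved a trade-off between the oracle complexity of a black-box smoothing method and the smoothness it achieves. The idea behind their proof is that concentration of measure makes a Lipschitz function look flat: at polynomially many points of a ball of radius $r$ that are in random position relative to the function, its values agree up to $\tO(r/\sqrt d)$. A classical smoother therefore cannot see the slope. We use this flatness as a resource. The cost of simulating a potential on a quantum computer depends on the \emph{range} of its values, and not on its slope. As a result, the exact gradient of a randomized smoothing of $f(\cdot)$ can be applied to a quantum particle as a force, at a cost proportional to the smoothing radius. We obtain a new trade-off between oracle complexity and smoothness, and the speedup comes from choosing a radius far smaller than the accuracy $\epsilon$ would allow.

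Several ingredients are borrowed. Randomized smoothing in nonsmooth convex optimization was analyzed by \citet{duchi2012randomized}. Converting an expectation into a phase goes back to \citet{gilyen2019optimizing}, and optimizing by Schr\"odinger dynamics to \citet{leng2023quantum}. Classical Hamiltonian dynamics with random restarts were studied by \citet{fu2025hamiltonian}, and evaluating the force at a random time in each step is due to \citet{shen2019randomized} and \citet{bourabee2025unadjusted}. The main new step in the analysis is a bound on the energy gained by the particle under very long time steps, which we obtain from convexity.

The rest of the paper is organized as follows. \secref{sec:preliminaries} sets up the model, and \secref{sec:results} states the results. \secref{sec:algorithm} describes the algorithm and its two guarantees, which are proved in \secref{sec:proofs}. \secref{sec:discussion} lists what remains open, and \appref{app:technical} contains two technical lemmas.

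\section{Preliminaries}\label{sec:preliminaries}

\textbf{Notation.} Vectors are written in bold, $\BB$ is the closed Euclidean unit ball of $\reals^d$, and $\Pi$ is the projection onto it. We write $[z]_+=\max\{z,0\}$, $\Delta$ for the Laplacian, and $\norm{\cdot}_F$ for the Frobenius norm of a tensor. The letter $C$ denotes an absolute constant that may change from line to line, and $\tO(\cdot)$ hides polylogarithmic factors in the problem parameters. We assume $\epsilon\leq1/2$. An \emph{$\epsilon$-minimizer} of $f:\BB\to\reals$ is a point $\bx\in\BB$ with $f(\bx)\leq\min_\BB f+\epsilon$. We normalize $f(\mathbf{0})=0$. The case of a $G$-Lipschitz function on a ball of radius $R$ follows by replacing $\epsilon$ with $\epsilon/(GR)$.

\textbf{Quantum value oracles.} A query is the unitary $|\bx,y\rangle\mapsto|\bx,y\oplus\tilde f(\bx)\rangle$, where $\bx$ ranges over a finite $\eta$-net of $\BB$, and $\tilde f(\bx)$ is a fixed-point binary number within $\eta$ of $f(\bx)$. Our algorithms need only logarithmically many bits of precision. As usual in query complexity, operations that do not depend on $f(\cdot)$ are free. We describe the algorithms using registers in $L^2(\reals^d)$, which does not add power. Indeed, after deferring all measurements and random choices, the states reached under the finitely many possible oracles involve only a finite-dimensional subspace of the workspace, and we may restrict to it.

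\textbf{Randomized smoothing.} Throughout, $\bxi,\bzeta$ are independent $\Ncal(\mathbf{0},I_d)$ vectors, and $u_s(\bx):=\E\,u(\bx+s\bxi)$. If $u$ is scalar or vector valued with $\norm{u}\leq1$, then Bessel's inequality for Hermite polynomials gives the dimension-free bound
\begin{equation}\label{eq:bessel}
\norm{\nabla^ju_s(\bx)}_F^2\leq j!\,s^{-2j}\qquad\text{for all }j\geq0~.
\end{equation}
For a convex $1$-Lipschitz $F$, taking $u=\nabla F$ shows that $0\preceq\nabla^2F_s\preceq I/s$. We also use the identity
\begin{equation}\label{eq:product}
u_{s/\sqrt2}\cdot u'_{s/\sqrt2}=\Big(\E_{\bzeta}\big[u(\cdot+\tfrac s2\bzeta)\,u'(\cdot-\tfrac s2\bzeta)\big]\Big)_{s/2}~,
\end{equation}
which holds because $\frac s2(\bxi+\bzeta)$ and $\frac s2(\bxi-\bzeta)$ are independent $\Ncal(\mathbf{0},\frac{s^2}{2}I_d)$ vectors.

\textbf{Wave functions.} A \emph{state} is a Schwartz function $\varphi:\reals^d\to\mathbb{C}$ of unit $L^2$ norm. Measuring its position returns a point with density $|\varphi|^2$. Functions of $\bx$ act on states by multiplication, and $\inner{A}_\varphi:=\inner{\varphi,A\varphi}$. Given a parameter $h>0$, the momentum operator is $\bp=-ih\nabla$. For vectors of operators we sum over coordinates, as in $\norm{\bp\varphi}^2=\sum_j\norm{p_j\varphi}^2$. Given a real potential $V$, the \emph{free flow} and the \emph{kick} are the unitaries
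\[
U_t:=\exp\big(-it\textstyle\sum_jp_j^2/(2h)\big)~,\qquad K_\theta:=\exp(-i\theta V/h)~.
\]
They satisfy $U_t^\dagger\bx U_t=\bx+t\bp$ and $K_\theta^\dagger\bp K_\theta=\bp-\theta\nabla V$. For a function $u$ we write $u^t:=U_t^\dagger uU_t=u(\bx+t\bp)$. All our potentials have bounded derivatives of every positive order, so both unitaries map states to states.

\section{Beating the Classical First-Order Rate}\label{sec:results}

Our main result requires nothing beyond convexity and Lipschitz continuity.

\begin{theorem}\label{thm:main}
Let $d\geq1/\epsilon$. There is a quantum algorithm that, given a value oracle for any convex $1$-Lipschitz $f:\BB\to\reals$, returns an $\epsilon$-minimizer with probability at least $2/3$, using
\[
\tO\big(d^{1/3}\epsilon^{-7/6}\big)
\]
queries.
\end{theorem}

For $d<1/\epsilon$, the known $\tO(d)$ bound is smaller than this one. Comparing \thmref{thm:main} with the classical lower bound gives the following.

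\begin{corollary}
Let $d=\lceil\epsilon^{-a}\rceil$ for a fixed $a\in(7/4,5/2)$. Then $\tO(\epsilon^{-a/3-7/6})$ quantum value queries suffice, whereas randomized classical algorithms need $\Omega(\epsilon^{-\min\{a,2\}})$ first-order queries, which is polynomially more.
\end{corollary}

Our second result concerns maxima of linear functions, with the accuracy proportional to the optimal value. This is the problem of finding a linear separator whose margin is within a constant factor of the best one.

\begin{theorem}\label{thm:margin}
Fix a constant $A\geq1$, and let $\epsilon^{-2}\leq d\leq\epsilon^{-4}$. Suppose $f(\bx)=\max_{1\leq i\leq N}\inner{\ba_i,\bx}$ for unknown vectors $\ba_i\in\BB$, and that $\min_\BB f\geq-A\epsilon$. There is a quantum algorithm that, given $N$ and a value oracle for $f(\cdot)$, returns an $\epsilon$-minimizer with probability at least $2/3$, using $d^{1/4}\epsilon^{-1}\cdot\mathrm{polylog}(dN/\epsilon)$ queries.
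\end{theorem}

The classical $\Omega(\epsilon^{-2})$ lower bound of \citet{garg2021no} is proved with functions of this form. The following table summarizes the situation at $d=\Theta(\epsilon^{-2})$, up to logarithmic factors.
\begin{center}
\begin{tabular}{|c||c|c|c|}
\hline
& Classical (tight) & Previous quantum & This paper\\\hline\hline
Lipschitz convex functions & $d$ & $d$ & $d^{11/12}$\\\hline
Functions in \thmref{thm:margin}, $N=\mathrm{poly}(d)$ & $d$ & $d$ & $d^{3/4}$\\\hline
\end{tabular}
\end{center}

Informally, the algorithm releases a wave packet from rest in the potential $f(\cdot)$ and lets it move for time about $\epsilon^{-1/2}$. If energy is conserved, then convexity forces a constant fraction of the optimality gap to become kinetic energy on average. Measuring the position at a random time therefore shrinks the gap by a constant factor.

The difficulty is to keep the energy nearly constant while applying the force only $T\ll\epsilon^{-2}$ times. With $T$ kicks of strength $\tau=1/(T\sqrt\epsilon)$, each kick may add $\tau^2$ to the energy. The total is $1/(\epsilon T)$, and requiring this to be at most $\epsilon$ gives back the classical rate. Most of this error cancels if the force changes little during a step. We therefore replace $f(\cdot)$ by its smoothing at scale $s$, and show that the error drops by a factor of about $\tau^2/s$, up to a quantum correction. A classical algorithm could not benefit, since it sees the smoothed gradient only through noisy samples. Our algorithm applies that gradient exactly, with logarithmically many queries, as long as $s\leq h/\tau$. The price is the spread of the wave packet, which limits how large $h$ can be. This is where the dimension enters.

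\section{Using a Smoothing Without Computing Its Gradient}\label{sec:algorithm}

Both theorems follow from one algorithm, which works on the following class.

\begin{definition}
A convex $1$-Lipschitz function $F:\reals^d\to\reals$ is \emph{$(N,\rho)$-admissible} if $F(\Pi\bx)\leq F(\bx)$ for all $\bx$, and $F=F^{(1)}+F^{(2)}$, where $F^{(1)}$ is a maximum of $N$ affine functions with gradients in $\BB$, and $F^{(2)}$ is convex and $\rho$-Lipschitz.
\end{definition}

Such a function attains its minimum $F^*$ at some $\bx^*\in\BB$.

\subsection{The Algorithm}

Let $\epsilon\leq\rho\leq1$, and set
\[
w=\sqrt{2\log N}~,\quad\sigma=\frac{\epsilon}{w+\rho\sqrt d}~,\quad h=\sigma\sqrt{\frac\epsilon d}~,\quad Z=\frac{\sqrt d}{\sigma\epsilon^2}~,\quad\kappa=\sqrt{2\log\frac{d^{3/2}}{\sigma\epsilon}}~.
\]
Given an integer $T$, we further set
\begin{equation}\label{eq:parameters}
\tau=\frac{1}{T\sqrt\epsilon}~,\qquad s=\frac h\tau=\frac{\sigma\epsilon T}{\sqrt d}~,\qquad\delta=\frac{\tau^2}{s}=\frac{Z}{T^3}~,\qquad V=F_s~.
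\end{equation}
One \emph{stage} of the algorithm takes a point $\bx_0\in\BB$ and proceeds as follows:
\begin{enumerate}
\item Prepare the state $\psi_0$, the square root of the density of $\Ncal(\bx_0,\sigma^2I_d)$.
\item Draw $n\in\{0,\dots,T-1\}$ with probability proportional to $T-1-n$.
\item For $k=0,\dots,n-1$, draw $t_k$ uniformly from $[0,\tau]$, and let $\psi_{k+1}=U_{\tau-t_k}K_\tau U_{t_k}\psi_k$.
\item Measure the position of $\psi_n$, and return its projection onto $\BB$.
\end{enumerate}
The only operation that depends on $F$ is the kick $K_\tau=\exp(-iF_s/s)$.

\subsection{Main guarantees}

The first guarantee is that a kick is cheap. This is where the flatness of Lipschitz functions is used.

\begin{proposition}\label{prop:kick}
Let $F$ be $1$-Lipschitz, $s\leq1$ and $\nu\in(0,1/2)$. Suppose we can coherently evaluate a function $\tilde F$ with $|\tilde F(\bx)-F(\bx)|\leq\eta(1+\norm{\bx})$. There is a circuit with $\Ocal(\log(1/\nu))$ evaluations that maps each $\varphi\otimes|0\rangle$ to within distance $C\big(\nu+\eta(\norm{\bx\varphi}+\sqrt d)/s\big)$ of $(e^{-iF_s/s}\varphi)\otimes|0\rangle$.
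\end{proposition}

The second guarantee is that few kicks suffice.

\begin{proposition}\label{prop:stage}
There is an absolute constant $C_0$ such that the following holds. Suppose that $F$ is $(N,\rho)$-admissible and
\begin{equation}\label{eq:T}
C_0\,\kappa\cdot\max\left\{Z^{1/3},~\Big(\frac{Z}{\epsilon^2}\Big)^{1/4},~\Big(\frac{\rho Z^2}{\epsilon}\Big)^{1/6},~\Big(\frac{wZ^2}{\epsilon^2}\Big)^{1/7}\right\}~\leq~T~\leq~\frac{\sqrt d}{\epsilon}~.
\end{equation}
Then the output $\bx_1$ of a stage satisfies $\E F(\bx_1)-F^*\leq0.9\,(F(\bx_0)-F^*)+5\epsilon$.
\end{proposition}

\begin{remark}[What is being simulated]
In the setting of \thmref{thm:main}, the total phase applied during a stage is $T/s=d/\epsilon^2$, far more than the number of queries. There is no conflict, because the oracle returns values in binary, so a large phase costs no more than a small one. Also, we never claim that $\psi_k$ is close to a solution of the Schr\"odinger equation. We control only its energy and its distance from a minimizer.
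\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of \thmref{thm:main} and \thmref{thm:margin}}

Suppose first that $F$ is admissible and $T$ satisfies \eqref{eq:T}. Run $R=\Ocal(\log(1/\epsilon))$ consecutive stages, starting from $\mathbf{0}$. The initial gap is at most $1$, so by \propref{prop:stage} the final expected gap is at most $0.9^R+50\epsilon\leq51\epsilon$. By Markov's inequality, the gap is at most $510\epsilon$ with probability at least $0.9$.

We implement the kicks using \propref{prop:kick}. Initially $\norm{\bp\psi_0}=\sqrt\epsilon/2$ and $\norm{\bx\psi_0}\leq2$, and each kick changes the norm of the momentum by at most $\tau$. Thus every state $\varphi$ arising in an exact stage has $\norm{\bp\varphi}\leq2/\sqrt\epsilon$ and $\norm{\bx\varphi}\leq4/\epsilon$. Taking $\nu$ and $\eta$ inverse-polynomially small makes the error of each kick at most $1/(100RT)$, so the output distribution changes by at most $0.01$ in total variation. The number of evaluations of $F$ is $\tO(T)$. Since we may divide $\epsilon$ by a constant, it remains to construct $F$ and to choose $T$.

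For \thmref{thm:main}, define $\Phi(\bx,m)=mf(\bx/m)+2(m-1)$ for $m\geq\max\{1,\norm{\bx}\}$. This function is jointly convex, being a perspective function plus an affine one, and it is $1$-Lipschitz in $\bx$. For $m'\geq m$,
\[
|m'f(\bx/m')-mf(\bx/m)|\leq(m'-m)|f(\bx/m')|+m\norm{\bx}\Big(\frac1m-\frac1{m'}\Big)\leq2(m'-m)~,
\]
so $\Phi$ is nondecreasing and $4$-Lipschitz in $m$. Hence $F(\bx):=\frac15\Phi(\bx,\max\{1,\norm{\bx}\})$ is convex and $1$-Lipschitz. It equals $f/5$ on $\BB$, and $F(\bx)\geq F(\Pi\bx)$ because $f\geq-1$. It can be evaluated as \propref{prop:kick} requires, by querying $f(\cdot)$ at a net point near $\Pi\bx$. So $F$ is $(1,1)$-admissible, with $w=0$ and $Z=d/\epsilon^3$. The maximum in \eqref{eq:T} is
\[
\max\big\{d^{1/3}\epsilon^{-1},~d^{1/4}\epsilon^{-5/4},~d^{1/3}\epsilon^{-7/6}\big\}=d^{1/3}\epsilon^{-7/6}\leq\sqrt d/\epsilon~,
\]
where both steps use $d\geq1/\epsilon$.

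For \thmref{thm:margin}, let $\rho=\min\{A\epsilon,1\}$ and $F(\bx)=\frac12\big(f(\bx)+\rho[\norm{\bx}-1]_+\big)$. Since $f(\cdot)$ is positively homogeneous and $f\geq-\rho$ on $\BB$, this function is $(N,\rho)$-admissible and can be evaluated by a query near $\Pi\bx$. As $d\geq\epsilon^{-2}$, we have $Z=\tO(d/\epsilon^2)$. Up to logarithmic factors, the maximum in \eqref{eq:T} is
\[
\max\big\{d^{1/3}\epsilon^{-2/3},~d^{1/4}\epsilon^{-1},~d^{2/7}\epsilon^{-6/7}\big\}=d^{1/4}/\epsilon\leq\sqrt d/\epsilon~,
\]
where the equality uses $d\leq\epsilon^{-4}$.

In both cases, the lower bound on $T$ in \eqref{eq:T} exceeds the upper bound by at most a polylogarithmic factor. To remove this factor, we add coordinates on which $f(\cdot)$ does not depend before constructing $F$. Multiplying $d$ by $L$ multiplies the maximum in \eqref{eq:T} by at most $L^{1/3}$, and the upper bound by $L^{1/2}$. So a polylogarithmic $L$ leaves room for an integer $T$ of the claimed order. \qed

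\subsection{Proof of \propref{prop:kick}}

We use the following Hamiltonian simulation theorem \citep{low2019hamiltonian,gilyen2019quantum}. Suppose a unitary $W$ satisfies $\langle0|W|0\rangle=H/b$ for a Hermitian $H$, where $|0\rangle$ is a state of an ancillary register. Then $e^{-iH}$ can be implemented to error $\nu$ with $\Ocal(b+\log(1/\nu))$ controlled applications of $W$ and $W^\dagger$.

For fixed $\bx$, let
\[
X=\frac{F(\bx+s\bxi)-F(\bx+s\bzeta)}{s}~,
\]
and define $\tilde X$ in the same way from $\tilde F$. The variable $X$ has mean zero and is a $\sqrt2$-Lipschitz function of $(\bxi,\bzeta)$. By Gaussian concentration, $\Pr[|X|>z]\leq2e^{-z^2/4}$. Thus $X$ is of constant size, although the two points are typically at distance about $s\sqrt{2d}$. Let $b=4\sqrt{\log(1/\nu)}$, and let $c(\cdot)$ clip its argument to $[-b,b]$. Integrating the tail bound gives $\E(X-c(X))^2\leq8\nu^4$.

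Define $H(\bx,\bzeta)=\E_{\bxi}\,c(\tilde X)$. Controlled on $(\bx,\bzeta)$, let $W$ prepare the square root of the Gaussian density in a register $\bxi$, rotate a qubit so that its amplitude on $|0\rangle$ is $c(\tilde X)/b$, and undo the preparation. This takes $\Ocal(1)$ evaluations, including those needed to erase the computed values, and $\langle0|W|0\rangle=H(\bx,\bzeta)/b$. The theorem, applied separately for each $(\bx,\bzeta)$, implements $e^{-iH}$ with $\Ocal(\log(1/\nu))$ evaluations.

The circuit prepares the square root of the Gaussian density in a register $\bzeta$, applies the phase $e^{-i\Theta}$ with $\Theta=\tilde F(\bx+s\bzeta)/s+H(\bx,\bzeta)$, and undoes the preparation. For every $\bzeta$ we have $F(\bx+s\bzeta)/s+\E_{\bxi}X=F_s(\bx)/s$. Since $c(\cdot)$ is $1$-Lipschitz,
\[
\Big(\E_{\bzeta}\big(\Theta-F_s(\bx)/s\big)^2\Big)^{1/2}\leq\sqrt8\,\nu^2+C\eta(\norm{\bx}+\sqrt d)/s~.
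\]
Squaring and integrating against $|\varphi(\bx)|^2$ proves the claim. \qed

\subsection{Proof of \propref{prop:stage}}

We take $C_0$ large compared with all the constants $C$ below, which do not depend on it. Since $\rho\geq\epsilon$, we have $\sigma^2d\leq1$, $\kappa\geq1$ and $Z\geq d/\epsilon^2$. Hence \eqref{eq:T} implies
\[
T\geq100~,\qquad\tau^2\leq\epsilon~,\qquad\delta\leq1/16~,\qquad s\leq\sigma~.
\]
Using $\E\max_i\inner{\ba_i,\bxi}\leq w$ for any $N$ vectors $\ba_i\in\BB$, we get $F\leq F_r\leq F+r\epsilon/\sigma$ for all $r>0$. In particular, $F\leq V\leq F+\epsilon$.

Gaussian integration by parts gives $\Delta F^{(1)}_s(\bx)=\E\inner{\nabla F^{(1)}(\bx+s\bxi),\bxi}/s\leq w/s$. Ordinary integration by parts gives $\inner{\Delta F^{(2)}_s}_\varphi=-2\re\inner{\varphi\nabla F^{(2)}_s,\nabla\varphi}$. So every state satisfies
\begin{equation}\label{eq:laplacian}
0\leq\inner{\Delta V}_\varphi\leq w/s+2\rho\norm{\bp\varphi}/h~.
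\end{equation}

For the analysis, we continue the random sequence $\psi_k$ indefinitely and set $\psi_{-1}=U_{-\tau}\psi_0$. Let
\[
g=\norm{\nabla V}^2~,\qquad v_k=\inner{V}_{\psi_k}~,\qquad H_k=\tfrac12\norm{\bp\psi_k}^2+v_k~,\qquad\Ecal=\max_{0\leq k\leq T}\E H_k-F^*~.
\]
The quantity $\Ecal$ is finite, and $\E\norm{\bp\psi_k}^2\leq2\Ecal$ for $0\leq k\leq T$. Most of the proof is devoted to bounding $\Ecal$.

We start with the effect of a kick on later observations. It is governed by the identity $\frac{d}{d\theta}\inner{A}_{K_\theta\varphi}=\inner{\frac ih[V,A]}_{K_\theta\varphi}$ and by the next lemma, whose proof appears in \appref{app:technical}.

\begin{lemma}\label{lem:commutator}
For every state $\varphi$ and $|r|\leq2\tau$,
\[
\Big|\inner{\tfrac ih[V,V^r]}_\varphi+r\re\inner{(\nabla V)^r\varphi,\nabla V\varphi}\Big|\leq2\delta|r|~,\qquad\Big|\inner{\tfrac ih[V,g^r]}_\varphi\Big|\leq4|r|/s~.
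\]
Consequently, for $|\theta|\leq\tau$,
\begin{equation}\label{eq:remove}
\big|\inner{V}_{U_rK_\theta\varphi}-\inner{V}_{U_r\varphi}\big|\leq4\tau^2~,\qquad\big|\inner{g}_{U_rK_\theta\varphi}-\inner{g}_{U_r\varphi}\big|\leq8\delta~.
\end{equation}
\end{lemma}

Next we study the free flow. For a smooth field $M$ of real symmetric matrices, define
\[
\Qcal_\varphi[M]:=h^2\int\Big(\sum_{j,l}M_{jl}\,\partial_j\bar\varphi\,\partial_l\varphi-\tfrac14|\varphi|^2\sum_{j,l}\partial_j\partial_lM_{jl}\Big)d\bx~.
\]
This is the quantum counterpart of $\bp^\top M\bp$. The standard virial identity for the free Schr\"odinger equation states that
\begin{equation}\label{eq:virial}
\frac{d}{dt}\inner{u}_{U_t\varphi}=\re\inner{\bp\,U_t\varphi,\nabla u\,U_t\varphi}~,\qquad\frac{d^2}{dt^2}\inner{u}_{U_t\varphi}=\Qcal_{U_t\varphi}[\nabla^2u]~.
\end{equation}
Unlike its classical counterpart, $\Qcal_\varphi[M]$ can be negative when $M\succeq0$. Smoothing limits how negative it can be, as the following lemma shows. It is also proved in \appref{app:technical}.

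\begin{lemma}\label{lem:positivity}
If $M=\tilde M_{s/2}$ for a bounded field $\tilde M\succeq0$, then $\Qcal_\varphi[M]\geq-\tau^2\inner{\tr M}_\varphi$ for every state $\varphi$.
\end{lemma}

The rate of change of the force under the free flow is the vector of operators $\bB$, given by
\[
B_j=-ih\big(\nabla\partial_jV\cdot\nabla+\tfrac12\Delta\partial_jV\big)~,\qquad\text{so that}\quad\frac{d}{dt}(\nabla V)^t=U_t^\dagger\bB U_t~.
\]
We now use convexity to control both $\bB$ and the second derivative of $g$ by the single quantity
\[
\Gamma(\varphi):=\Qcal_\varphi[\nabla^2V]+2\tau^2\inner{\Delta V}_\varphi~.
\]

\begin{lemma}\label{lem:gamma}
Every state $\varphi$ satisfies $\Gamma(\varphi)\geq0$, as well as
\[
\norm{\bB\varphi}^2\leq\frac2s\big(\Gamma(\varphi)+1\big)~,\qquad\Qcal_\varphi[\nabla^2g]\geq-\frac{8\kappa}{s}\big(\Gamma(\varphi)+\norm{\bp\varphi}^2+1\big)~.
\]
\end{lemma}
\begin{proof}
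Let $s_1=s/\sqrt2$ and $W=F_{s_1}$, so that $V=W_{s_1}$. Write $W_\pm=W(\cdot\pm\frac s2\bzeta)$, and define $\tilde V=\E_{\bzeta}W_+$ and $\tilde g=\E_{\bzeta}\inner{\nabla W_+,\nabla W_-}$. By \eqref{eq:product},
\[
V=\tilde V_{s/2}~,\qquad g=\tilde g_{s/2}~,\qquad(\nabla^2V)^2=\big(\E_{\bzeta}[\nabla^2W_+\nabla^2W_-]\big)_{s/2}~.
\]
Since $\tilde V$ is convex, \lemref{lem:positivity} gives $\Gamma(\varphi)\geq0$.

For the second claim, expanding the square and integrating by parts shows that for a real vector field $\bb$,
\[
h^2\norm{(\bb\cdot\nabla+\tfrac12\dv\bb)\varphi}^2=\Qcal_\varphi[\bb\bb^\top]+\frac{h^2}{4}\Big\langle\sum_{j,l}\partial_jb_l\,\partial_lb_j\Big\rangle_\varphi~.
\]
We sum this over $\bb=\nabla\partial_1V,\dots,\nabla\partial_dV$ and use $\norm{\nabla^3V}_F^2\leq2/s^4$. As $h^2/s^4=\delta/s$, we obtain
\[
\norm{\bB\varphi}^2\leq\Qcal_\varphi[(\nabla^2V)^2]+1/s~.
\]
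For every unit vector $\bv$, the bound $0\preceq\nabla^2W\preceq I/s_1$ gives
\begin{equation}\label{eq:cocoercive}
\E_{\bzeta}\big|\inner{\nabla^2W_+\bv,\nabla^2W_-\bv}\big|\leq\E_{\bzeta}\norm{\nabla^2W_+\bv}^2\leq\bv^\top\nabla^2\tilde V\bv/s_1~.
\end{equation}
Hence \lemref{lem:positivity} applies to $M=\nabla^2V/s_1-(\nabla^2V)^2$, whose trace is at most $\Delta V/s_1$. It yields $\Qcal_\varphi[(\nabla^2V)^2]\leq\Gamma(\varphi)/s_1$, which proves the second claim.

For the third claim, fix unit vectors $\bv,\be$ and let $q=\bv^\top\nabla^2W\bv\in[0,1/s_1]$. By convexity, $q$ is the convolution of a nonnegative measure with a Gaussian density. So for each $\bx$ there is a nonnegative measure $\lambda$ on $\reals$ with $e^{t^2/2}q(\bx+ts_1\be)=\int e^{tz}d\lambda(z)$ for all $t$. Using $z\leq\kappa+e^{\kappa(z-\kappa)}$,
\[
s_1\inner{\nabla q(\bx),\be}=\int z\,d\lambda(z)\leq\kappa q(\bx)+e^{-\kappa^2/2}q(\bx+\kappa s_1\be)\leq\kappa q(\bx)+e^{-\kappa^2/2}/s_1~.
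\]
This bounds $\norm{\nabla q}$. Differentiating $\tilde g$ twice, and using \eqref{eq:cocoercive} together with $\norm{\nabla W}\leq1$, we get
\[
|\bv^\top\nabla^2\tilde g\,\bv|\leq\frac{2+2\kappa}{s_1}\bv^\top\nabla^2\tilde V\bv+\frac{2e^{-\kappa^2/2}}{s_1^2}\leq L\,\bv^\top\nabla^2\tilde V\bv+\beta~,\qquad L=\frac{6\kappa}{s}~,\quad\beta=\frac{4}{sd}~.
\]
Here we used $e^{-\kappa^2/2}=\sigma\epsilon/d^{3/2}\leq s/d$. Thus \lemref{lem:positivity} applies to $M=\nabla^2g+L\nabla^2V+\beta I$, whose trace is at most $2L\Delta V+2\beta d$. Since $\Qcal_\varphi[I]=\norm{\bp\varphi}^2$, it yields
\[
\Qcal_\varphi[\nabla^2g]\geq-L\Gamma(\varphi)-\beta\norm{\bp\varphi}^2-2\beta d\tau^2~,
\]
which finishes the proof.
\end{proof}

The quantity $\Gamma$ can be large at a given moment, for instance when the particle hits a kink of $F$. However, it is nonnegative and is essentially a second derivative in time, so its average is small. To make this precise, for $t,\theta\in[0,\tau]$ consider the free trajectory
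\[
\chi_{k,t,\theta}(t'):=U_{t'-t}K_\theta U_t\psi_k~,\qquad\text{and let}\qquad Y_k:=\sup_{t,\theta\in[0,\tau]}\int_0^\tau\Gamma(\chi_{k,t,\theta}(t'))\,dt'~.
\]

\begin{lemma}\label{lem:average}
For every $n\leq T$,
\[
\E\sum_{k<n}Y_k\leq C\big(\sqrt\Ecal+T\tau(1+w\delta)+T\rho\delta\sqrt\Ecal\big)~.
\]
\end{lemma}
\begin{proof}
Fix $k,t,\theta$, write $\chi=\chi_{k,t,\theta}$, and let $u(t')=\inner{V}_{\chi(t')}$. Let $\omega$ be the continuous piecewise linear function that equals $1$ on $[0,\tau]$, vanishes outside $[-\tau,2\tau]$, and is linear in between. Since $\Gamma\geq0$, \eqref{eq:virial} gives
\[
\int_0^\tau\Gamma(\chi)\leq\int\omega\,\Gamma(\chi)=\frac{u(2\tau)-u(\tau)-u(0)+u(-\tau)}{\tau}+2\tau^2\int\omega\,\inner{\Delta V}_{\chi}~.
\]
We have $\norm{\bp\chi(t')}\leq\norm{\bp\psi_k}+\tau$ and $\tau^2/h=\delta/\tau$. So by \eqref{eq:laplacian}, the last term is at most $C(\tau+\tau w\delta+\rho\delta\norm{\bp\psi_k})$.

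For $j\in\{-1,0,1,2\}$, both $\chi(j\tau)$ and $\psi_{k+j}$ are obtained from $\psi_k$ by a free flow of total duration $j\tau$, interrupted by at most two kicks. Each kick has strength at most $\tau$ in absolute value, and occurs within time $2\tau$ of the end. Removing the kicks one at a time, starting from the last one applied, \eqref{eq:remove} shows that $|u(j\tau)-v_{k+j}|\leq12\tau^2$. Therefore, for every realization of the random times,
\[
Y_k\leq\frac{(v_{k+2}-v_k)-(v_{k+1}-v_{k-1})}{\tau}+C\big(\tau+\tau w\delta+\rho\delta\norm{\bp\psi_k}\big)~.
\]
The first terms telescope when we sum over $k<n$. Kicks do not change $\inner{V}$, so by \eqref{eq:virial} the two remaining boundary terms obey $|v_{k+1}-v_{k-1}|\leq2\tau(\norm{\bp\psi_k}+\tau)$, for $k\in\{0,n\}$. Taking expectations and using $\E\norm{\bp\psi_k}\leq\sqrt{2\Ecal}$ proves the lemma.
\end{proof}

The following lemma is the heart of the proof. It shows that, in expectation over the time of the kick, the energy error of order $\tau^2$ cancels up to a telescoping term.

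\begin{lemma}\label{lem:step}
Let $\hat H_k=H_k+\frac{\tau^2}{12}\inner{g}_{\psi_k}$. Then
\[
\E[\hat H_{k+1}\mid\psi_k]-\hat H_k\leq C\kappa\tau\delta\big(Y_k+\tau+\tau\norm{\bp\psi_k}^2\big)~.
\]
\end{lemma}
\begin{proof}
Write $\psi=\psi_k$, $t=t_k$, $r=\tau-t$ and $G(t)=\inner{g}_{U_t\psi}$. The free flow preserves the kinetic energy, and the kick changes it by
\[
-\tau\re\inner{\bp\,U_t\psi,\nabla V\,U_t\psi}+\tfrac{\tau^2}{2}G(t)~.
\]
By \eqref{eq:virial}, the average of the first term over $t$ is exactly $\inner{V}_\psi-\inner{V}_{U_\tau\psi}$. Hence, writing $\varphi_\theta=K_\theta U_t\psi$,
\begin{align}
\E_tH_{k+1}-H_k&=\E_t\Big[\tfrac{\tau^2}{2}G(t)+\inner{V}_{\psi_{k+1}}-\inner{V}_{U_\tau\psi}\Big]\nonumber\\
&=\E_t\Big[\tfrac{\tau^2}{2}G(t)+\int_0^\tau\inner{\tfrac ih[V,V^r]}_{\varphi_\theta}\,d\theta\Big]~.\label{eq:energy}
\end{align}
By \lemref{lem:commutator} and the polarization identity,
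\[
\inner{\tfrac ih[V,V^r]}_{\varphi_\theta}\leq-\tfrac r2\inner{g}_{\varphi_\theta}-\tfrac r2\inner{g}_{U_r\varphi_\theta}+\tfrac r2\big\|\big((\nabla V)^r-\nabla V\big)\varphi_\theta\big\|^2+2\delta r~.
\]
Here $\inner{g}_{\varphi_\theta}=G(t)$, and $|\inner{g}_{U_r\varphi_\theta}-G(\tau)|\leq8\delta$ by \eqref{eq:remove}. By the Cauchy--Schwarz inequality and \lemref{lem:gamma},
\[
\big\|\big((\nabla V)^r-\nabla V\big)\varphi_\theta\big\|^2\leq r\int_t^\tau\norm{\bB\chi_{k,t,\theta}(t')}^2dt'\leq\frac{2\tau}{s}(Y_k+\tau)~.
\]
Substituting these bounds into \eqref{eq:energy} and recalling that $\tau^2/s=\delta$, we get
\begin{equation}\label{eq:energy2}
\E_tH_{k+1}-H_k\leq\tfrac\tau2\E_t[t\,G(t)]-\tfrac{\tau^2}{4}G(\tau)+C\tau\delta(Y_k+\tau)~.
\end{equation}

It remains to compare $G$ with its linear interpolation. We have $U_{t'}\psi=\chi_{k,t,0}(t')$, so \eqref{eq:virial} and \lemref{lem:gamma} give $\int_0^\tau[-G'']_+\leq\frac{8\kappa}{s}(Y_k+\tau+\tau\norm{\bp\psi}^2)$. Moreover,
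\[
G(t)\leq\Big(1-\frac t\tau\Big)G(0)+\frac t\tau G(\tau)+\tau\int_0^\tau[-G'']_+~.
\]
Since $\E_t[t(1-t/\tau)]=\tau/6$ and $\E_t[t^2/\tau]=\tau/3$, \eqref{eq:energy2} becomes
\[
\E_tH_{k+1}-H_k\leq\frac{\tau^2}{12}\big(G(0)-G(\tau)\big)+C\kappa\tau\delta\big(Y_k+\tau+\tau\norm{\bp\psi}^2\big)~.
\]
Finally, $G(0)=\inner{g}_{\psi_k}$, and $|G(\tau)-\inner{g}_{\psi_{k+1}}|\leq8\delta$ by \eqref{eq:remove}.
\end{proof}

\begin{lemma}\label{lem:energy}
$\Ecal\leq1.06\,(F(\bx_0)-F^*)+3\epsilon$.
\end{lemma}
\begin{proof}
We sum \lemref{lem:step} over $k<n$ and apply \lemref{lem:average}. Let $\mu=\kappa T\tau^2\delta$. Using $T\tau=\epsilon^{-1/2}\geq1$ and $\sqrt\Ecal\leq1+\Ecal$, we get for every $n\leq T$ that
\[
\E\hat H_n-\hat H_0\leq C\Big(\mu(1+\Ecal)+\mu w\delta+\kappa\rho\delta^2\sqrt{\Ecal/\epsilon}\Big)~.
\]
By \eqref{eq:parameters} and \eqref{eq:T}, each of the three quantities
\[
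\mu=\frac{\kappa Z}{\epsilon T^4}~,\qquad\mu w\delta=\frac{\kappa wZ^2}{\epsilon T^7}~,\qquad\kappa\rho\delta^2=\frac{\kappa\rho Z^2}{T^6}
\]
is at most $\epsilon/C_0$. So for $C_0$ large enough, $\E\hat H_n-\hat H_0\leq(\Ecal+\epsilon)/20$.

For the initial state, $\norm{\bp\psi_0}^2=dh^2/(4\sigma^2)=\epsilon/4$ and $v_0=F_{\sqrt{s^2+\sigma^2}}(\bx_0)\leq F(\bx_0)+\sqrt2\epsilon$. Hence $\hat H_0\leq F(\bx_0)+2\epsilon$. As $H_n\leq\hat H_n$, we conclude that $\Ecal\leq F(\bx_0)-F^*+2\epsilon+(\Ecal+\epsilon)/20$, and the lemma follows by rearranging.
\end{proof}

We now turn the energy bound into progress. Follow the state continuously through the free flows and kicks, and let $J=\frac12\inner{\norm{\bx-\bx^*}^2}$. Let $J_k$ and $\dot J_k$ be its value and derivative at $\psi_k$. We have $J_0\leq(4+\sigma^2d)/2\leq5/2$, and $\dot J_0=0$ because $\psi_0$ is real.

During the free flows of step $k$, \eqref{eq:virial} gives $\ddot J=\inner{\sum_jp_j^2}\leq(\norm{\bp\psi_k}+\tau)^2$. At the kick, $J$ is continuous and $\dot J$ jumps by
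\[
-\tau\inner{\nabla V\cdot(\bx-\bx^*)}\leq-\tau\big(\inner{V}-V(\bx^*)\big)\leq-\tau\big(\inner{V}-F^*-\epsilon\big)~,
\]
by convexity. At that moment, $\inner{V}\geq\max\{F^*,\,v_k-\tau\norm{\bp\psi_k}\}$. For $z=\norm{\bp\psi_k}$ we have $(z+\tau)^2+\tau z\leq2z^2+4\epsilon$ and $(z+\tau)^2\leq2z^2+2\epsilon$, where $2z^2=4(H_k-v_k)$. It follows that
\begin{align*}
\dot J_{k+1}-\dot J_k&\leq\tau\big(4(H_k-F^*)-5(v_k-F^*)+5\epsilon\big)~,\\
J_{k+1}-J_k&\leq\tau\dot J_k+\tau^2\big(4(H_k-F^*)+3\epsilon\big)~.
\end{align*}
Let $e_k=\E v_k-F^*$. Summing twice and taking expectations,
\[
0\leq\E J_T\leq\frac52+\tau^2\sum_{k<T}(T-1-k)(4\Ecal+5\epsilon-5e_k)+T\tau^2(4\Ecal+3\epsilon)~.
\]
Let $\bar e$ be the average of the $e_k$ with weights proportional to $T-1-k$. Dividing by $\tau^2T(T-1)/2=(1-1/T)/(2\epsilon)$ and using $T\geq100$, we get $5\bar e\leq4.1\Ecal+11\epsilon$. The stage measures $\psi_n$ with exactly these weights, and $F\circ\Pi\leq F\leq V$. So by \lemref{lem:energy},
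\[
\E F(\bx_1)-F^*\leq\bar e\leq0.9\,(F(\bx_0)-F^*)+5\epsilon~,
\]
which proves the proposition. \qed

\section{Discussion}\label{sec:discussion}

We have shown that the classical rate $\min\{d,\epsilon^{-2}\}$ of nonsmooth convex optimization is not optimal for quantum algorithms. In particular, the $\Omega(\epsilon^{-2})$ lower bound of \citet{garg2021no} cannot be extended to dimensions polynomially smaller than $\epsilon^{-5/2}$. For the functions of \thmref{thm:margin} with polynomially many pieces, it cannot hold in dimensions polynomially smaller than $\epsilon^{-4}$.

We do not determine the exact quantum complexity, and we do not claim that our exponents are optimal. At $d=\epsilon^{-2}$, the result of Garg et al.\ gives a lower bound of $\tilde\Omega(d^{1/2})$, to be compared with our $\tO(d^{11/12})$. For general convex functions we obtain no speedup when $\epsilon^{-5/2}\leq d\leq\epsilon^{-4}$, nor in the high-accuracy regime $d\leq\epsilon^{-7/4}$. One visible source of loss is the term $2\tau^2\inner{\Delta V}$ in $\Gamma$, which accounts for the failure of convexity along quantum trajectories. It produces the last two terms of the maximum in \eqref{eq:T}. Without it, the bound of \thmref{thm:main} would be $\tO(d^{1/4}\epsilon^{-5/4})$ for $d\leq\epsilon^{-3}$, but we do not know how to remove it.

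Our bounds concern queries only. The other operations are Gaussian state preparation, Fourier transforms and arithmetic, so an efficient circuit seems plausible, but we have not analyzed one. Finally, \propref{prop:kick} does not use convexity. It would be interesting to know whether it also helps in nonsmooth nonconvex optimization, the setting in which \citet{kornowski2021oracle} identified the limits of classical smoothing.

\appendix

\section{Technical lemmas}\label{app:technical}

The two lemmas below are versions of the composition formula and of the sharp G\aa rding inequality from phase space analysis (see \citealt{folland1989harmonic}). We prove them directly, because we need constants that do not depend on the dimension.

\begin{proof}[Proof of \lemref{lem:commutator}]
The proof uses only that $F$ is $1$-Lipschitz. Let $\by=\bx+r\bp$, so that $u^r=u(\by)$ and $[x_j,y_l]=ihr\mathbf{1}_{j=l}$. The Weyl relation reads
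\[
e^{i\bk\cdot\bx}e^{i\bk'\cdot\by}=e^{-ihr\bk\cdot\bk'}e^{i\bk'\cdot\by}e^{i\bk\cdot\bx}~.
\]
Note that $h|r|/s^2\leq2\delta\leq1/8$. By \eqref{eq:product}, $g$ is the smoothing at scale $s/2$ of a function bounded by $1$.

Assume first that $F$ is periodic. Then the Fourier coefficients of $V$ and of $g$ are $\Ocal(e^{-s^2\norm{\bk}^2/8})$, while $h|r|\norm{\bk}\norm{\bk'}\leq s^2(\norm{\bk}^2+\norm{\bk'}^2)/16$. So we may expand $e^{-ihr\bk\cdot\bk'}$ in a power series and sum over the frequencies, with absolute convergence. For $u\in\{V,g\}$ this gives
\[
[V(\bx),u(\by)]=\sum_{|\alpha|\geq1}\frac{(ihr)^{|\alpha|}}{\alpha!}\,\partial^\alpha u(\by)\,\partial^\alpha V(\bx)~.
\]
By the Cauchy--Schwarz inequality, the terms with $|\alpha|=j$ have total expectation at most
\[
\frac{(h|r|)^j}{j!}\,\sup\norm{\nabla^ju}_F\,\sup\norm{\nabla^jV}_F
\]
in absolute value. By \eqref{eq:bessel}, $\norm{\nabla^jV}_F\leq\sqrt{(j-1)!}\,s^{1-j}$ and $\norm{\nabla^jg}_F\leq\sqrt{j!}\,(2/s)^j$.

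Now multiply by $i/h$ and take real parts, noting that $\inner{\frac ih[V,u^r]}_\varphi$ is real. For $u=V$, the terms with $j=1$ give $-r\re\inner{(\nabla V)^r\varphi,\nabla V\varphi}$, and the rest contribute at most
\[
|r|\sum_{j\geq2}\frac1j\Big(\frac{h|r|}{s^2}\Big)^{j-1}\leq2\delta|r|~.
\]
For $u=g$, the whole sum is at most $\frac sh\sum_{j\geq1}(2h|r|/s^2)^j\leq4|r|/s$.

For a general $F$, restrict it to the cube $[-m,m]^d$ and extend it periodically by reflections. The resulting functions are $1$-Lipschitz. As $m\to\infty$, the associated $V$, $\nabla V$ and $g$ converge pointwise to the original ones, and they are dominated by a fixed function of linear growth. Since $\varphi$ and $U_r\varphi$ are Schwartz functions, both inequalities pass to the limit.

Finally, the first inequality implies $|\inner{\frac ih[V,V^r]}_\varphi|\leq2|r|$. Integrating this bound and the second inequality over the strength of the kick gives \eqref{eq:remove}.
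\end{proof}

\begin{proof}[Proof of \lemref{lem:positivity}]
Let $a=s/2$, and write $\dv\dv M=\sum_{j,l}\partial_j\partial_lM_{jl}$. Gaussian integration by parts gives
\[
\E[\tilde M(\bx+a\bxi)\bxi]=a\dv M(\bx)~,\qquad\E[\bxi^\top\tilde M(\bx+a\bxi)\bxi]=\tr M(\bx)+a^2\dv\dv M(\bx)~.
\]
Consider the complex vector $\bv=\nabla\varphi(\bx)+\varphi(\bx)\bxi/(2a)$. Since $\tilde M\succeq0$,
\begin{align*}
0&\leq\int\E\big[\bv^\dagger\tilde M(\bx+a\bxi)\bv\big]d\bx\\
&=\int\Big(\nabla\varphi^\dagger M\nabla\varphi+\tfrac12\dv M\cdot\nabla|\varphi|^2+|\varphi|^2\Big(\frac{\tr M}{4a^2}+\tfrac14\dv\dv M\Big)\Big)d\bx\\
&=\frac{\Qcal_\varphi[M]}{h^2}+\frac{\inner{\tr M}_\varphi}{s^2}~,
\end{align*}
where we integrated the second term by parts. The lemma follows since $h/s=\tau$.
\end{proof}

\end{document}
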